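# Short broadcasts need huge keys: lower bounds for unconditionally secure broadcast encryption

Claude

*Autonomous unpublished manuscript*

## Abstract

In broadcast encryption, $n$ users store keys in advance. A center later chooses a subset of them and sends one broadcast, which that subset can decrypt and the other users together cannot. The trade-off between key storage and broadcast length has been studied since the 1990s. Strong lower bounds were known only for schemes built from set systems, or for broadcasts no longer than the message.

We prove that every unconditionally secure scheme with $N$-bit keys needs broadcasts of $\Omega(n/\log^2N)$ bits. Since $O(n/\log N)$ bits suffice for a one-bit message, the optimal length with polynomial keys is $n^{1-o(1)}$. The bound also holds in the random oracle model when key generation does not query the oracle.

For long messages, let $\alpha$ and $\beta$ be the key and broadcast lengths per message bit. For linear schemes the optimal storage is $2^{\Theta(n/\beta)}$. For arbitrary schemes, polynomial $\alpha$ forces $\beta=n^{\Omega(1)}$.

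## 1. The problem and the results

Logarithms are to base 2, and $U_S=(U_i)_{i\in S}$.

### 1.1 Model

Broadcast encryption is due to Berkovits [1] and to Fiat and Naor [2]. The users hold keys $U=(U_1,\dots,U_n)$, which are finite random variables with an arbitrary joint law $\mu$. Public parameters correlated with the keys count as part of every key.

After the keys are distributed, a *privileged set* $P\subseteq[n]$ is chosen. Everyone learns $P$ for free. The users outside $P$ are *revoked*. The center computes a broadcast $B$ from $U$, $P$, private coins and a message $M$ independent of $U$. A separate master secret adds no generality, since the center can sample it from its conditional law given $U$.

We require security for only one broadcast, which makes the lower bounds stronger.

A scheme is **perfect** if $M$ is uniform with $H(M)>0$ and, for every $P$,
$$H(M\mid B,U_i)=0\quad(i\in P),\qquad I(M;B,U_{[n]\setminus P})=0 .$$
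It has **ratios** $(\alpha,\beta)$ if $H(U_i)\le\alpha H(M)$ for all $i$ and $H(B)\le\beta H(M)$ for all $P$.

It is **linear** with ratios $(\alpha,\beta)$ if, over some finite field $\mathbb F$:

- the center's randomness is a uniform vector $x\in\mathbb F^d$;
- the message lies in $\mathbb F^\ell$;
- each $U_i$ consists of at most $\alpha\ell$ linear forms in $x$;
- each broadcast consists of at most $\beta\ell$ linear forms in $(M,x)$.

### 1.2 Previous results

**Upper bound.** The following scheme is folklore. For an integer $\beta\le n$, split the users into $\beta$ nearly equal groups. Give every nonempty subset of a group its own independent key. For each group $G$ that meets $P$, broadcast $M$ padded with the key of $P\cap G$. This scheme is perfect and linear, with
$$\alpha=2^{\lceil n/\beta\rceil-1}. \tag{1}$$
Thus $N$-bit keys allow one bit to be sent with $O(n/\log N)$ bits. Further constructions appear in [5, 6, 7]. The linear framework of Padró, Gracia, Martín and Morillo [6] generalizes most earlier proposals.

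**Lower bounds.** These are of three kinds.

1. When the broadcast is no longer than the message, exponential storage is necessary. See Blundo and Cresti [3] and Kurosawa, Yoshida, Desmedt and Burmester [4].
2. Essentially tight bounds are known in set-system models, where each key belongs to a fixed subset of users and keys are used in a prescribed way. See Luby and Staddon [8], Naor, Naor and Lotspiech [9], and Austrin and Kreitz [10]. These models exclude general correlations between keys, even linear ones.
3. The general trade-off was posed by Blundo, Frota Mattos and Stinson [5], who give a converse equivalent to $\alpha+\beta\ge3$. Sun [11] solved some cases without collusion. He describes the optimality of the known schemes as "largely unknown due to the lack of converse".

To my knowledge, no superpolynomial storage bound was known for arbitrary schemes, or for all linear schemes, even at $\beta=2$. In particular, it was open whether polynomial-size keys allow broadcasts of $n^{1-\varepsilon}$ bits. With computational security, pairings allow far shorter broadcasts [12].

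### 1.3 New results

The first theorem allows errors. It also allows public randomness $\rho$, of any length and independent of the keys and the message, which is available to all parties.

**Theorem 1 (arbitrary schemes).** Let $M$ be a uniform bit, let broadcasts lie in $\{0,1\}^c$, and let $H(U_i)\le N$ for all $i$, where $N\ge1$. Let $1\le r\le n/3$. Suppose that for every $P$ with exactly $r$ revoked users:

- each privileged user outputs $M$ with probability at least $0.9$;
- the revoked users together cannot guess $M$ with probability above $0.6$.

Then
$$c+1>\frac{r}{48(\log N+8)^2}.$$

Taking $r=\lfloor n/3\rfloor$ and comparing with (1), the optimal broadcast length with polynomial keys lies between $\Omega(n/\log^2n)$ and $O(n/\log n)$. Broadcasts of $n^{1-\varepsilon}$ bits require keys of $2^{\Omega(n^{\varepsilon/2})}$ bits. The theorem also applies to perfect schemes with longer messages, by restricting them to two messages.

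The attack in the proof forges a key without looking at $\rho$, and then runs the honest decoder once. Taking $\rho$ to be a random oracle gives the following.

**Corollary.** Theorem 1 holds in the random oracle model for every scheme whose key generation does not query the oracle. Security is needed only against computationally unbounded attackers who make as many queries as one decryption.

Tang and Zhang [13] made the same assumption on key generation in proving a polynomial trade-off for traitor tracing.

Theorem 1 says nothing when the message itself has $n$ or more bits. The next two theorems hold for every message length.

**Theorem 2 (linear schemes).** Every perfect linear scheme with ratios $(\alpha,\beta)$ satisfies
$$\alpha\ge\frac{n}{32\beta}\exp\!\Big(\frac{\lfloor n/4\rfloor}{4\beta}\Big).$$

Together with (1) and the trivial bound $\alpha\ge1$, this shows that the optimal linear storage satisfies $\log(2\alpha)=\Theta(n/\beta)$ throughout $1\le\beta\le n$.

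**Theorem 3 (arbitrary schemes, long messages).** Every perfect scheme with ratios $(\alpha,\beta)$, where $\beta\ge2$, satisfies, for every integer $j\ge2$,
$$\alpha\ge\frac1{4n}\Big(\frac{n}{\beta^{24j\log j}}\Big)^{j}.$$

If $\alpha\le n^d$ for an integer $d\ge1$ and $n\ge5$, then the choice $j=2d+4$ gives $\beta>n^{1/(48j\log j)}$.

### 1.4 Method and credits

A related setting appears in the work of Kamel, Sarkiss, Wigger and Rekaya-Ben Othman [14] on wiretap broadcast channels whose receivers cache secret keys before the demands are known. Their converse (Appendix A of [14]) reveals the caches one after another. It then uses the chain rule to charge the resulting secrecy gains to a single storage budget. Their eavesdropper has no cache, so revocation does not arise.

Our accounting is similar, with "revealing a cache" corresponding to "revoking its owner", and we apply it recursively. At each step, the chain rule splits the budget into the part that a block of users knows and the part that survives revealing that block. We realize both parts as new instances of the same problem. After $L$ steps, one key must pay for $2^L$ instances.

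Several tools are borrowed:

- Conditional resampling is the copy construction of Zhang and Yeung [15].
- Section 2.3 uses the forward–backward martingale decomposition of Lyons and Zheng, in the spirit of Naor, Peres, Schramm and Sheffield [16].
- Lemma 5 adapts Serfling's martingale method for sampling without replacement [17].
- The extremal subspace in Section 3 is of Harder–Narasimhan type.

## 2. Proof of Theorem 1

We build a random walk on key vectors. Lemma 4 shows that, given the revoked keys, the walk forgets any one of its initial keys. On the other hand, if broadcasts are short, the walk barely changes how users decode. Together these facts let the revoked users forge a working key.

### 2.1 A branching chain rule

For $S\subseteq[n]$, to *resample $x$ outside $S$* is to draw $x'$ from $\mu$ conditioned on $x'_S=x_S$. The transition kernel is
$$\kappa_S(x,x')=\frac{\mu(x')\,\mathbf 1[x'_S=x_S]}{\Pr[U_S=x_S]}.$$
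It is reversible: $\mu(x)\kappa_S(x,x')=\mu(x')\kappa_S(x',x)$. In particular, it preserves $\mu$.

Fix disjoint blocks $T_1,\dots,T_L\subseteq[n]$ and a user $i$. For $s\in\{0,1\}^L$, start with $X_0\sim\mu$ and $R_0=\emptyset$. For $l=1,\dots,L$:

- if $s_l=0$, set $R_l=R_{l-1}\cup T_l$ and $X_l=X_{l-1}$;
- if $s_l=1$, set $R_l=R_{l-1}$ and obtain $X_l$ by resampling $X_{l-1}$ outside $R_{l-1}\cup T_l$.

Every $X_l$ has law $\mu$. Put $Z=(X_0)_i$ and
$$\Phi(s_1\cdots s_l)=I\big(Z;X_l\mid (X_l)_{R_l}\big).$$

**Lemma 4.** $\sum_{s\in\{0,1\}^L}\Phi(s)=H(U_i)$.

*Proof.* For the empty string, $\Phi=I(Z;X_0)=H(U_i)$. It therefore suffices to show that $\Phi(s0)+\Phi(s1)=\Phi(s)$ for each proper prefix $s$.

Let $X$ and $R$ be the state after $s$, let $T$ be the next block, and let $X'$ be $X$ resampled outside $R\cup T$. By definition,
$$\Phi(s0)=I(Z;X\mid X_{R\cup T}).$$
The vector $X'$ agrees with $X$ on $R\cup T$, and it is independent of $Z$ given those coordinates. Hence
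$$\Phi(s1)=I(Z;X'_T\mid X'_R)+I(Z;X'\mid X'_{R\cup T})=I(Z;X_T\mid X_R).$$
The two terms add up to $I(Z;X\mid X_R)=\Phi(s)$. ∎

### 2.2 Adaptive sampling without replacement

Write $g(A)$ for the average of a function $g$ over a set $A$.

**Lemma 5.** Let $|P|\ge2t$, and let $u_1,\dots,u_t\in P$ be adapted to a filtration $(\mathcal F_a)$. Put $Q_a=P\setminus\{u_1,\dots,u_a\}$. Suppose that, given $\mathcal F_{a-1}$, the element $u_a$ is uniform on $Q_{a-1}$. Let $g_a:P\to[0,1]$ be $\mathcal F_{a-1}$-measurable. Then
$$Y=\sum_{a=1}^t\big(g_a(u_a)-g_a(Q_t)\big)$$
satisfies $\mathbb E\,e^{\theta Y}\le e^{t\theta^2/2}$ for all real $\theta$.

*Proof.* Let $Y_a=\sum_{v\le a}\big(g_v(u_v)-g_v(Q_a)\big)$, so that $Y_0=0$ and $Y_t=Y$. For every function $g$,
$$g(Q_{a-1})-g(Q_a)=\frac{g(u_a)-g(Q_{a-1})}{|Q_a|}.$$
Therefore
$$Y_a-Y_{a-1}=h_a(u_a)-h_a(Q_{a-1}),\qquad\text{where } h_a=g_a+\frac1{|Q_a|}\sum_{v\le a}g_v .$$
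The function $h_a$ is $\mathcal F_{a-1}$-measurable. It takes values in $[0,2]$, because $a\le t\le|Q_a|$.

So, given $\mathcal F_{a-1}$, the increment has mean zero and lies in an interval of length 2. By Hoeffding's lemma, its conditional moment generating function is at most $e^{\theta^2/2}$. Iterating over $a$ proves the claim. ∎

Suppose that $2^c$ variables $Y_b$, with any dependence among them, each satisfy this bound. Jensen's inequality gives $\exp(\theta\,\mathbb E\max_b|Y_b|)\le2^{c+1}e^{t\theta^2/2}$. Optimizing over $\theta>0$ yields
$$\mathbb E\max_b|Y_b|\le\sqrt{2t(c+1)\ln2}. \tag{2}$$

### 2.3 The walk preserves decoding

Suppose that the conclusion of Theorem 1 fails. Set
$$L=\lceil\log N\rceil+7,\qquad k=48(c+1)L .$$
Then $Lk\le r$, and hence $n-r\ge2Lk$.

Write $\mathrm{Dec}_u(U_u,P,B,\rho)\in\{0,1\}$ for the output of user $u$. We may take the decoders to be deterministic, by moving their coins into $\rho$. Consider the following experiment.

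1. Choose $s\in\{0,1\}^L$ and a set $P$ of size $n-r$, uniformly and independently.
2. Choose disjoint ordered blocks $T_1,\dots,T_L$ of $k$ users each. The choice is uniform subject to $T_l\subseteq P$ when $s_l=1$ and $T_l\cap P=\emptyset$ when $s_l=0$.
3. Let $Q=P\setminus\bigcup_lT_l$, and choose $i\in Q$ uniformly.
4. Run the walk of Section 2.1. Use its **final** state $X_L$ as the real key vector $U$.
5. Draw $\rho$ and $M$ independently of everything so far, and encrypt $M$ for $P$ to obtain $B$.

Given $(s,P,T_1,\dots,T_L,i)$, the vector $U$ has law $\mu$. So step 5 is an honest execution of the scheme, and
$$\Pr[\mathrm{Dec}_i(U_i,P,B,\rho)=M]\ge0.9. \tag{3}$$

We now show that the **initial** key $Z=(X_0)_i$ also decrypts well. For a string $b\in\{0,1\}^c$, a set $A\subseteq P$ and a key vector $x$, define
$$f^b_A(x)=\frac1{|A|}\sum_{u\in A}\mathrm{Dec}_u(x_u,P,b,\rho).$$

**Lemma 6.** $\mathbb E\max_b\big|f_Q^b(X_L)-f_Q^b(X_0)\big|\le2\sqrt{(c+1)L\ln2/k}<0.241$.

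*Proof.* Condition on $s$, $P$, $\rho$ and all blocks with $s_l=0$. Let $A_1,\dots,A_J$ be the other blocks, in order. Their $Jk$ entries are a uniform sample from $P$ without replacement, and $Q$ is the set of users not sampled.

Let $V_0=X_0$, and let $V_a$ be the state just after the $a$-th resampling. Then $V_J=X_L$. The vectors $V_{a-1}$ and $V_a$ agree on $A_a$, so $f^b_{A_a}(V_{a-1})=f^b_{A_a}(V_a)$. Telescoping gives
$$k\big(f_Q^b(V_J)-f_Q^b(V_0)\big)=Y_b^{+}-Y_b^{-},$$
where
$$Y_b^{+}=k\sum_{a=1}^J\big(f^b_{A_a}(V_{a-1})-f^b_Q(V_{a-1})\big),\qquad
Y_b^{-}=k\sum_{a=1}^J\big(f^b_{A_a}(V_a)-f^b_Q(V_a)\big).$$

*The forward sum.* Generate the variables in the order $V_0,A_1,V_1,\dots,A_J,V_J$, drawing each block one user at a time. Each draw is uniform among the users of $P$ not yet drawn. The function $u\mapsto\mathrm{Dec}_u((V_{a-1})_u,P,b,\rho)$ is known before $A_a$ is drawn. So Lemma 5 applies to $Y_b^{+}$ with $t=Jk$.

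*The backward sum.* Given the blocks, every transition kernel is reversible with respect to $\mu$. Hence $(V_J,\dots,V_0)$ is a Markov chain that starts from $\mu$ and uses the same kernels in reverse order. The reversed list of blocks is again a uniform sample without replacement.

The same joint law is therefore obtained by generating $V_J,A_J,V_{J-1},\dots,A_1,V_0$ in that order, each draw of a user being uniform among those remaining. In this order $V_a$ is known before $A_a$ is drawn. So Lemma 5 also applies to $Y_b^{-}$.

By (2), the conditional expectation of the maximum in the lemma is at most
$$\frac2k\sqrt{2Jk(c+1)\ln2}.$$
Since $\mathbb EJ=L/2$, Jensen's inequality gives the stated bound. Its value is $2\sqrt{(\ln 2)/48}<0.241$. ∎

The user $i$ is uniform in $Q$ given the blocks, the walk and $(s,P,\rho,M,B)$. Hence
$$\Pr[\mathrm{Dec}_i(Z,P,B,\rho)=M]-\Pr[\mathrm{Dec}_i(U_i,P,B,\rho)=M]
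=\mathbb E\big[(2M-1)\big(f_Q^B(X_0)-f_Q^B(X_L)\big)\big].$$
Lemma 6 bounds the maximum over all strings $b$, so it applies however $B$ depends on the keys. With (3), we obtain
$$\Pr[\mathrm{Dec}_i(Z,P,B,\rho)=M]>0.659. \tag{4}$$

### 2.4 The attack

Give the revoked coalition the data $(s,P,T_1,\dots,T_L,i)$, which are independent of the real keys. Since $R_L\cap P=\emptyset$, the coalition knows $U_{R_L}$. It proceeds as follows:

1. Sample $Z'$ from the conditional law of $Z$ given these data and $U_{R_L}$.
2. Output $\mathrm{Dec}_i(Z',P,B,\rho)$.

For fixed data, the relative entropy of the law of $(Z,U)$ with respect to that of $(Z',U)$ is $I(Z;U\mid U_{R_L})=\Phi(s)$. By Pinsker's inequality, their total variation distance is at most $\sqrt{\Phi(s)(\ln2)/2}$. The triple $(\rho,M,B)$ is generated from $U$ by the same channel in both cases, so appending it does not increase the distance.

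The tuple $(T_1,\dots,T_L,i)$ is independent of $s$. Indeed, for each $s$ its law is invariant under all permutations of $[n]$, so it is a uniform list of $Lk+1$ distinct users. We may therefore average over $s$ with the blocks and $i$ fixed. Lemma 4 gives
$$\mathbb E\,\Phi(s)\le N2^{-L}\le 1/128 .$$

By Jensen's inequality, replacing $Z$ by $Z'$ in (4) costs at most $\sqrt{(\ln2)/256}<0.053$. So the attack succeeds with probability greater than $0.606$.

Some fixed value of the data achieves at least this average. For the corresponding set $P$, security fails. This contradiction proves Theorem 1.

The sampling of $Z'$ does not use $\rho$, so the Corollary follows as well. ∎

## 3. Proof of Theorem 2

Let $E_i$ be the span of the linear forms in $x$ held by user $i$, and put $E_R=\sum_{i\in R}E_i$. Then $\dim E_i\le\alpha\ell$.

**Step 1: what a broadcast provides.** Fix $P$, and let $R=[n]\setminus P$. Write $B=GM+G'x$. Let $K$ be the row space of $G'$, so that $\dim K\le\beta\ell$.

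Let $i\in P$. By correctness, the kernel of the map $(M,x)\mapsto(B,U_i)$ lies in $\{M=0\}$. So there is an identity $M=CB+Dx$ in which the rows of $D$ lie in $E_i$. Setting $M=0$ shows that $D=-CG'$.

Suppose that a row vector $y\ne0$ had $yD\in E_R$. Then the revoked users could compute the uniform symbol $yM=yCB+yDx$, contradicting security. The row space $V_i$ of $D$ therefore satisfies
$$V_i\subseteq K\cap E_i,\qquad\dim V_i=\ell,\qquad V_i\cap E_R=0. \tag{5}$$
In particular, $\alpha\ge1$ and $\beta\ge1$.

**Step 2: an extremal subspace.** Put $\lambda=n/(4\beta)$. Among all spaces of linear forms in $x$, choose $W$ to maximize
$$F(W)=\sum_{i=1}^n\dim(W\cap E_i)-\lambda\dim W .$$
Write $W_i=W\cap E_i$. Since $F(W)\ge F(0)=0$,
$$\dim W\le n\alpha\ell/\lambda=4\alpha\beta\ell .$$
For every subspace $A\subseteq W$, the inequality $F(A)\le F(W)$ reads
$$\sum_i\big(\dim(A+W_i)-\dim A\big)\ge\lambda(\dim W-\dim A). \tag{6}$$

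**Step 3: reveal keys greedily.** Start with $A_0=0$. At step $t$, choose a user $u_t$ to maximize
$$g_t=\dim(A_{t-1}+W_{u_t})-\dim A_{t-1},$$
and put $A_t=A_{t-1}+W_{u_t}$. The gains $g_t$ are nonincreasing in $t$.

By (6), $g_t\ge(\dim W-\dim A_{t-1})/(4\beta)$. With $q=\lfloor n/4\rfloor$, it follows that
$$\dim W-\dim A_q\le4\alpha\beta\ell\,e^{-q/(4\beta)}. \tag{7}$$

**Step 4: revoke the revealed users.** Let $R=\{u_1,\dots,u_{2q}\}$ and $P=[n]\setminus R$, so that $|P|\ge n/2$. Take $K$ and $V_i$ as in (5).

Let $i\in P$. The space $V_i\cap W$ lies in $W_i$, and it meets $A_{2q}\subseteq E_R$ only in $0$. By the greedy rule, $\dim(V_i\cap W)\le g_{2q+1}$. Since $(W+K)\cap E_i$ contains $W_i+V_i$,
$$\dim\big((W+K)\cap E_i\big)-\dim W_i\ge\ell-g_{2q+1}.$$
For $i\notin P$, the left side is nonnegative. The inequality $F(W+K)\le F(W)$ now gives
$$|P|\,(\ell-g_{2q+1})\le\lambda\dim K\le n\ell/4 .$$
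Hence $g_{2q+1}\ge\ell/2$, and
$$\dim W-\dim A_q\ge g_{q+1}+\dots+g_{2q+1}\ge(q+1)\ell/2\ge n\ell/8 .$$
Comparing this with (7) proves the theorem. ∎

## 4. Proof of Theorem 3

We first find a block size at which one privileged block knows almost as much about the pair (message, broadcast) as $j$ such blocks do. We then apply the chain rule $j$ times, shrinking the budget by a large factor each time.

### 4.1 Symmetrization

Run an independent copy of the scheme for each permutation of the users. The product scheme is perfect and has the same ratios. Measure information in units of its message entropy.

Put $K_P=(M,B)$, and consider only privileged sets of size $\lfloor n/2\rfloor$. By symmetry,
$$g(a,b)=I(K_P;U_{A\cup R}),\qquad A\subseteq P,\quad R\cap P=\emptyset,\quad |A|=a,\quad |R|=b,$$
depends only on $a$ and $b$. It is nondecreasing in both arguments, and
$$g(a,b)\le I(K_P;U)=I(B;U\mid M)\le\beta .$$
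For $a\ge1$, correctness and security give
$$g(a,b)-g(0,b)\ge I(M;U_A\mid B,U_R)=1. \tag{8}$$
In particular, $\alpha\ge1$.

### 4.2 Parameters

Set
$$S=8j\lceil\log\beta\rceil,\qquad z=\lceil8j(S+2)\beta\rceil,\qquad\Lambda=8jz\,j^S .$$
We will prove that
$$4n\alpha\ge(n/\Lambda)^j. \tag{9}$$

This implies the theorem. Indeed, $S\le16j\log\beta$, so $j^S\le\beta^{16j\log j}$. Also $z\le153j^2\beta^2$, so
$$8jz\le\beta^{13+3\log j}\le\beta^{8j\log j}.$$
Thus $\Lambda\le\beta^{24j\log j}$.

Inequality (9) is trivial if $n<\Lambda$, so assume $n\ge\Lambda$. Put $w=\lfloor n/(2z)\rfloor$ and $m=\lfloor w/j^S\rfloor$. Then
$$j^S\le w\le n/2,\qquad m\ge\frac{n}{4zj^S}=\frac{2jn}{\Lambda}. \tag{10}$$

### 4.3 Choosing a scale

Let $\mathcal A=\{0,1,j,j^2,\dots,j^S\}$. The sum $\sum_{a\in\mathcal A}g(a,b)$ is nondecreasing in $b$ and lies in $[0,(S+2)\beta]$. So some $b\in\{0,w,\dots,(z-1)w\}$ satisfies
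$$g(a,b+w)-g(a,b)\le\frac1{8j}\qquad\text{for all }a\in\mathcal A. \tag{11}$$
Fix this $b$, and note that $b+w\le n/2$.

Put $\gamma(a)=g(a,b)-g(0,b)$. By (8), $1\le\gamma(a)\le\beta$ for $a\ge1$. Since $(1+\frac1{8j})^S\ge\beta$, some $k\in\{1,j,\dots,j^{S-1}\}$ satisfies
$$\gamma(jk)\le\Big(1+\frac1{8j}\Big)\gamma(k).$$
Write $\gamma=\gamma(k)\ge1$ and $\delta=\gamma/(4j)$. Together with (11), this gives
$$g(jk,b+w)-g(k,b)\le\delta. \tag{12}$$

Choose a set $R_0$ of size $b$ and blocks $T_{t,v}$ of size $k$, for $t\in[j]$ and $v\in[m]$, all disjoint. The blocks contain $jmk\le w$ users in total. Let $Y$ consist of the keys of $R_0$ and of all the blocks.

For each $\sigma\in[m]^j$, choose a privileged set of size $\lfloor n/2\rfloor$ that contains the *selected* blocks $T_{t,\sigma_t}$ and avoids $R_0$ and all other blocks. This is possible because $b+w\le n/2$. Write $K_\sigma$ for the corresponding pair (message, broadcast). It has two properties.

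**(a)** For each $t$, inequality (12) gives
$$I(K_\sigma;Y\mid U_{R_0\cup T_{t,\sigma_t}})\le\delta .$$

**(b)** If $R$ is the union of $R_0$ and some unselected blocks, then (11) gives
$$I(K_\sigma;Y\mid U_R)\ge g(k,b)-g(0,b+w)\ge\gamma-\frac1{8j}\ge\frac{3\gamma}4 .$$

From now on, each occurrence of $K_\sigma$ is a *fresh copy*. It is drawn from its conditional law given $Y$, and is independent of everything else given $Y$. For any previously constructed variable $Z$, we then have
$$I(K_\sigma;Y\mid Z)=H(K_\sigma\mid Z)-H(K_\sigma\mid Y).$$
This has two consequences.

- *Monotonicity:* the quantity does not increase when $Z$ is enlarged.
- *Subadditivity:* for a tuple of fresh copies, it is at most the sum of its values for the individual copies.

### 4.4 The recursion

**Claim.** For each $t=0,\dots,j$, there are a prefix $(\sigma_1,\dots,\sigma_t)$ and a random variable $W_t$ with the following properties. Let $R_t$ be the union of $R_0$ and the blocks $T_{t',v}$ with $t'\le t$ and $v<\sigma_{t'}$. Then
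$$h_t:=I(W_t;Y\mid U_{R_t})\le n\alpha\,(2j/m)^t, \tag{13}$$
and every $\sigma$ extending the prefix satisfies
$$I(K_\sigma;Y\mid W_t,U_{R_t})\le2t\delta. \tag{14}$$

*Proof.* For $t=0$, take $W_0=Y$. Now assume the claim for some $t<j$.

Reveal the blocks $T_{t+1,1},\dots,T_{t+1,m}$ in order. By the chain rule,
$$\sum_{v=1}^m I\big(W_t;U_{T_{t+1,v}}\mid U_{R_t},U_{T_{t+1,1}},\dots,U_{T_{t+1,v-1}}\big)\le h_t .$$
Let $\sigma_{t+1}$ be the index of a smallest term. Write $T=T_{t+1,\sigma_{t+1}}$ and $R=R_{t+1}$. Then
$$I(W_t;U_T\mid U_R)\le h_t/m .$$

Build a tuple $W$, starting from the empty tuple. While some $\sigma$ extending the new prefix has
$$I(K_\sigma;Y\mid W,U_R)>2(t+1)\delta,$$
append a fresh copy of that $K_\sigma$ to $W$.

Each addition raises $I(W;Y\mid U_R)$ by more than $2(t+1)\delta$. Since $H(Y)$ is finite, the process stops after some number $\nu\ge0$ of additions. Set $W_{t+1}=W$. Then (14) holds at level $t+1$, and
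$$h_{t+1}\ge2(t+1)\delta\nu. \tag{15}$$

In the other direction,
$$\begin{aligned}
h_{t+1}&=I(W;U_T\mid U_R)+I(W;Y\mid U_T,U_R)\\
&\le I(W_t;U_T\mid U_R)+I(W;Y\mid W_t,U_R)+I(W;Y\mid U_T,U_R)\\
&\le h_t/m+2t\delta\nu+\delta\nu .
\end{aligned}$$
The last line uses subadditivity and monotonicity, together with (14) at level $t$ and property (a). Substituting (15) gives
$$h_{t+1}\le\frac{h_t}m+\frac{2t+1}{2t+2}\,h_{t+1}.$$
Hence $h_{t+1}\le(2t+2)h_t/m\le(2j/m)h_t$, which is (13) at level $t+1$. ∎

At $t=j$, the prefix is a complete $\sigma$, and $R_j$ contains no selected block. By (b) and (14),
$$\frac{3\gamma}4\le I(K_\sigma;Y\mid U_{R_j})\le h_j+I(K_\sigma;Y\mid W_j,U_{R_j})\le h_j+\frac\gamma2 .$$
So $h_j\ge1/4$. By (13) and (10),
$$4n\alpha\ge\Big(\frac m{2j}\Big)^j\ge\Big(\frac n\Lambda\Big)^j .$$
This is (9), and Theorem 3 follows. ∎

## 5. What remains open

Theorem 1 rules out broadcasts of $n^{1-\varepsilon}$ bits with polynomial-size keys, for all unconditionally secure schemes. Theorem 2 determines the linear trade-off up to a constant in the exponent. Three refinements are not proved here.

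1. For nonlinear schemes, a factor of $\log N$ separates Theorem 1 from the construction (1).
2. For nonlinear schemes with long messages and polynomial $\alpha$, Theorem 3 gives $\beta=n^{\Omega(1)}$ rather than $\beta=n^{1-o(1)}$.
3. The Corollary assumes that key generation does not query the oracle. A full black-box separation from one-way functions would require removing this assumption.
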